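\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{examples}[theorem]{Examples}
\newtheorem*{question}{Questions}
\numberwithin{equation}{section}
\newcommand{\red}{\mathrm{red}}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}\newcommand{\PP}{\mathcal P}

\title[Kazhdan actions and the Baum-Connes conjecture]
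{Kazhdan actions, $K$-amenability, and the Baum-Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a countable group is $K$-amenable if and only if it has no
non-proper ergodic action with a form of property (T). Every group without such
an action satisfies the Baum-Connes conjecture with coefficients, for the
reduced, the maximal and the minimal exact crossed products. The link between
these statements is a nonlinear version of a-T-menability. As an application,
the conjecture holds whenever every infinite finitely generated subgroup admits
an unbounded action on a CAT(0) cube complex.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. A crossed product functor $\rtimes_\tau$ and a
separable $G$-$C^*$-algebra $A$ determine an assembly map
\begin{equation}\label{ass}
 K_*^{top}(G;A)\to K_*(A\rtimes_\tau G).
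\end{equation}
For the reduced crossed product, bijectivity of this map is the Baum-Connes
conjecture with coefficients \cite{BCH}. Baum, Guentner and Willett \cite{BGW}
proposed using instead the minimal exact and Morita compatible crossed product
$\rtimes_\E$. Their choice was designed to steer between two obstructions. The
first is property (T), which makes the maximal assembly map fail and rules out
the Dirac-dual Dirac method. The second is the presence of expanders in the
group \cite{Gr,Osa}. Expanders make the reduced assembly map fail \cite{HLS},
and according to the recent preprint \cite{OAI} they can do so even with
trivial coefficients.

The basic positive result is due to Higson and Kasparov \cite{HK}: if $G$ is
a-T-menable, then both the reduced and the maximal assembly maps are
isomorphisms, and $G$ is \emph{$K$-amenable} in the sense of Cuntz \cite{Cu}.
The last property is necessary for the Dirac-dual Dirac method to succeed
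\cite{Tu}. It is strictly weaker than a-T-menability, as
$\Z^2\rtimes SL(2,\Z)$ shows. Examples beyond the a-T-menable groups have come
from permanence results, notably for actions on trees \cite{JV,Pi,OO}. Thus a
wide gap separates the groups that can be handled in this way from those for
which an obstruction is visible.

In this paper we close the gap. We call an ergodic nonsingular action of $G$
\emph{Kazhdan} if almost equivariant maps from it to a unitary representation
are always close to equivariant maps. The proper actions $G/F$, with $F$ finite,
are Kazhdan for trivial reasons. We prove the following.
\begin{enumerate}[(i)]
\item The group $G$ is $K$-amenable if and only if it has no other Kazhdan
action.
\item In that case the map in line \eqref{ass} is an isomorphism for the
reduced, maximal and $\E$-crossed products, and all separable coefficients.
\item Infinite subgroups with property (T) and weakly embedded expanders both
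give rise to non-proper Kazhdan actions.
\item A group with a non-proper Kazhdan action has an infinite finitely
generated subgroup with property FW, the fixed point property for CAT(0) cube
complexes.
\end{enumerate}
So the two known obstructions are instances of a single one, and there is no
further obstruction to $K$-amenability. Any counterexample to the original or
the reformulated conjecture must have a non-proper Kazhdan action. The results
do not decide the conjectures for groups that do have one.

Failure of property (T) for one action yields only some almost equivariant maps
to Hilbert space, far less than a proper affine action. The main idea is to
collect all such maps at once. We adjoin an equivariant coordinate for every
almost equivariant map, allowing the maps to depend on the coordinates. A
minimax argument then yields either a Kazhdan action, or a single
\emph{nonlinear} almost equivariant self-map of a Hilbert space whose almost
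fixed points form a wandering set. We use this map in place of the base point
in the Higson-Kasparov argument.

Several ingredients are borrowed. Kazhdan actions are a variant of Zimmer's
property (T) for actions \cite{Zi,AD}. The minimax step is modelled on the way
Ostrovskii \cite{Ost} and Tessera \cite{Te} extract Poincar\'e inequalities from
the failure of coarse embeddability. The weighted Bott-Dirac operator is that
of \cite{HKT,HK}, and pairing $K$-theory with almost invariant projections
follows the almost flat bundles of \cite{CGM}.

\subsection*{Outline of the paper}

Section \ref{stmt} contains the definitions, the main theorem and some examples.
Section \ref{obs} shows that a non-proper Kazhdan action prevents
$K$-amenability. Section \ref{dich} contains the minimax argument. In Section
\ref{bott} we build the Bott-Dirac operator of a nonlinear map, and in Section
\ref{proof} we use it to complete the proof of the main theorem. Section
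\ref{fw} treats property FW, and Section \ref{end} raises some questions.

\section{Statement of the main theorem}\label{stmt}

Throughout, $G$ is a countable group, and a \emph{representation} is a unitary
representation of $G$ on a separable Hilbert space. We write
$(z,v)=\operatorname{Re}\langle z,v\rangle$. The letter $S$ always denotes a
finite symmetric subset of $G$ containing the identity. For a map $\xi$ from a
$G$-set to a representation, put
\[
 \partial\xi(z)=\max_{s\in S}\|\xi(sz)-s\xi(z)\|.
\]
The \emph{defect} of $\xi$ on $S$ is the supremum of $\partial\xi$.

Let $G$ act nonsingularly and ergodically on a standard probability space
$(Z,\mu)$. A uniformly bounded sequence of measurable maps $\xi_n$ from $Z$ to a
representation is \emph{almost equivariant} if $\xi_n(gz)-g\xi_n(z)\to0$ in
measure for each $g\in G$.

\begin{definition}\label{kaz}
The action is \emph{Kazhdan} if for every representation $H$ and every almost
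equivariant sequence $\xi_n:Z\to H$, there are equivariant measurable maps
$\eta_n:Z\to H$ with $\xi_n-\eta_n\to0$ in measure. It is \emph{proper} if there
is a non-zero equivariant measurable map $Z\to\ell^2(G)$.
\end{definition}

A non-zero vector in $\ell^2(G)$ attains its maximal modulus on a finite set. It
follows that the action is proper exactly when $Z$ is, modulo null sets, a
single orbit with finite stabilizers.

A map $\Xi$ from a representation $H$ to itself has \emph{finite type} if
\[
 \Xi(z)=\Xi_0\big((z,v_1),\dots,(z,v_m)\big)
\]
for some $v_i\in H$ and some continuous map $\Xi_0$ from $[-\infty,\infty]^m$ to
a finite dimensional subspace of $H$. Its \emph{almost fixed set} is the weakly
compact set
\[
 K=\{z\in H~|~\|z-\Xi(z)\|\le1\}.
\]
We say $K$ is \emph{wandering} if $gK\cap K=\emptyset$ for all but finitely many
$g$.

\begin{definition}\label{nl}
The group $G$ is \emph{nonlinearly a-T-menable} if for every $S$ and every
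$\epsilon>0$, some representation has a self-map of finite type whose defect on
$S$ is at most $\epsilon$ and whose almost fixed set is wandering.
\end{definition}

Finally, $G$ is \emph{$K$-amenable} if the class of the trivial representation
in $KK(C^*_{\max}(G),\C)$ is pulled back from $KK(C^*_\red(G),\C)$.

\begin{theorem}\label{main}
The following are equivalent for a countable group $G$.
\begin{enumerate}[(i)]
\item $G$ is $K$-amenable.
\item Every Kazhdan action of $G$ is proper.
\item $G$ is nonlinearly a-T-menable.
\end{enumerate}
If they hold, the assembly map in line \eqref{ass} is an isomorphism for every
separable $G$-$C^*$-algebra $A$ when $\tau$ is the reduced, the maximal or the
$\E$-crossed product, or any correspondence functor in the sense of \cite{BEW}.
\end{theorem}

\begin{examples}
(a) An a-T-menable group satisfies Definition \ref{nl} with \emph{constant}
maps. Take an almost invariant vector of norm three in a representation whose
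coefficients vanish at infinity.

(b) If a subgroup $\Gamma\le G$ has property (T), then $G/\Gamma$ is Kazhdan, as
one sees by evaluating at the trivial coset. It is proper only if $\Gamma$ is
finite.

(c) Suppose $G$ contains a weakly embedded expander. Thus there are expander
graphs $X_n$ and maps $f_n:X_n\to G$ such that $f_n(x)^{-1}f_n(y)$ lies in a
fixed $S$ for adjacent $x,y$, and such that all fibres of $f_n$ have size
$o(|X_n|)$. Let $\Xi$ be of finite type, with defect at most $\epsilon$ on $S$.
Brouwer's theorem gives a vector $z$ equal to the mean over $X_n$ of the
function $x\mapsto f_n(x)\Xi(f_n(x)^{-1}z)$. This function is
$\epsilon$-Lipschitz. If $\epsilon$ is small compared to the expansion, the
Poincar\'e inequality shows that $f_n(x)^{-1}z\in K$ for at least half of all
$x$. As $n$ is arbitrary, $K$ is not wandering. By Theorem \ref{main}, $G$ has a
non-proper Kazhdan action.
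\end{examples}

We fix a representation $\U$ that is an infinite multiple of a faithful
representation of $C^*_{\max}(G)$. By Voiculescu's theorem
\cite[Section 1.7]{BO}, every representation $H$ admits isometries
\begin{equation}\label{voic}
 W_k:H\to\U\quad\text{with}\quad\|W_kg-gW_k\|\to0\text{ for all }g\in G.
\end{equation}
If $H$ is weakly contained in the regular representation, the same holds with
$\U$ replaced by an infinite multiple $\ell^2(G)^\infty$ of $\ell^2(G)$.

\section{Kazhdan actions obstruct $K$-amenability}\label{obs}

Throughout this section $(Z,\mu)$ is a Kazhdan action. For a representation
$H$, let $V(H)$ be the closed subspace of equivariant maps in $L^2(Z,\mu;H)$,
and let $P$ be the projection onto it. By ergodicity, the pointwise inner
product of two elements of $V(H)$ is almost everywhere constant. Operators on
$H$ act pointwise on $L^2(Z,\mu;H)$.

\begin{lemma}\label{cpt}
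If $T$ is a compact operator on $H$, then $TP$ is compact. If $T$ is bounded and
$[T,g]$ is compact for all $g\in G$, then $(1-P)TP$ is compact.
\end{lemma}

\begin{proof}
It suffices to show that these operators send any orthonormal sequence
$(\eta_n)$ in $V(H)$ to a null sequence. For almost every $z$ the vectors
$\eta_n(z)$ are orthonormal, so they tend weakly to zero. Dominated convergence
gives the first statement. In the second case
\[
 T\eta_n(gz)-gT\eta_n(z)=[T,g]\eta_n(z)\to0,
\]
so there are equivariant maps $\eta_n'$ with $T\eta_n-\eta_n'\to0$ in measure.
Each $\eta_n'$ has constant norm, so this sequence is uniformly bounded and the
convergence holds in $L^2$.
\end{proof}

\begin{proposition}\label{necessary}
If $G$ is $K$-amenable, then every Kazhdan action of $G$ is proper.
\end{proposition}

\begin{proof}
Let $(H,F)$ be a graded Fredholm module over $C^*_{\max}(G)$, compressed to the
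subspace where the unit acts as the identity. By Lemma \ref{cpt}, $PFP$ is an
odd Fredholm operator on $V(H)$. Its graded index is additive, is invariant
under operator homotopies, and vanishes on degenerate modules. Hence it defines
a homomorphism $KK(C^*_{\max}(G),\C)\to\Z$; see \cite[Theorem 18.5.3]{Bl}. By
ergodicity its value on the trivial representation is one.

If $G$ is $K$-amenable, there is therefore a non-zero $\eta\in V(H)$ for some
$H$ weakly contained in the regular representation. With
$W_k:H\to\ell^2(G)^\infty$ as in line \eqref{voic}, the sequence $W_k\eta$ is
almost equivariant and has constant non-zero norm. So there is a non-zero
equivariant map from $Z$ to $\ell^2(G)^\infty$, and hence to $\ell^2(G)$.
\end{proof}

\section{The dichotomy}\label{dich}

Our goal in this section is to prove that (ii) implies (iii) in Theorem
\ref{main}. Fix $S$ and $\epsilon>0$; all defects are taken on $S$.

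Let $\V_0$ be a countable dense $G$-invariant subset of $\U$, and let
\[
 \Omega=[-\infty,\infty]^{\N\times\V_0},\qquad
 (g\omega)(j,v)=\omega(j,g^{-1}v).
\]
This is a compact metrizable $G$-space. If $\omega(j,\cdot)=(z,\cdot)$ for some
$z\in\U$, we say $\omega$ is \emph{finite at level $j$} and put
$z_j(\omega)=z$. Otherwise put $z_j(\omega)=0$. Each $z_j:\Omega\to\U$ is Borel
and equivariant.

Call a map from $\Omega$ to a representation \emph{admissible} if it is
continuous, depends on finitely many coordinates, takes values in a finite
dimensional subspace, and has defect at most one.

\begin{lemma}\label{approx}
Let $\mu$ be a Borel probability measure on $\Omega$. Every bounded Borel map
$\xi:\Omega\to H$ of defect at most one is an $L^2(\mu)$-limit of admissible
maps.
\end{lemma}

\begin{proof}
Say $\|\xi\|\le M$, and fix $R\in\N$ and $\theta>0$. By Lusin's theorem there is
a compact set $B$ with $\mu(B)>1-\theta$ on which $\omega\mapsto\xi(g\omega)$ is
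continuous for every $g\in S^{R+1}$. Then $\xi$ is continuous on the compact set
$S^{R+1}B$. Extend this restriction to a continuous map $\tilde\xi$ on $\Omega$
bounded by $M$. There is an open set $O\supseteq B$ with
$\partial\tilde\xi<1+\theta$ on $S^RO$. Choose a continuous
$\rho:\Omega\to[0,1]$ that is one on $B$ and zero outside $O$, and put
\[
 \chi(\omega)=\max_{g\in S^R}\big(\rho(g^{-1}\omega)-|g|/R\big),
\]
where $|g|$ is word length in $S$. Then $\chi$ is continuous, takes values in
$[0,1]$, is one on $B$ and zero outside $S^RO$, and satisfies
$|\chi(s\omega)-\chi(\omega)|\le1/R$ for $s\in S$. Hence $\chi\tilde\xi$ agrees
with $\xi$ on $B$ and has defect at most $1+\theta+M/R$. Approximate it
uniformly by a map of finitely many coordinates with finite dimensional range,
and rescale by a factor close to one.
\end{proof}

Choose sequences $\xi_j:\Omega\to\U$ and $\xi_j':\Omega\to\ell^2(G)$ that are
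uniformly dense among the admissible maps with these targets. Define
\[
 f_j(\omega)=\|z_j(\omega)-\xi_j(\omega)\|^2,\qquad
 f_j'(\omega)=\|\xi_j'(\omega)\|^2,
\]
except that $f_j(\omega)=\infty$ if $\omega$ is not finite at level $j$. Balls
in $\U$ are weakly compact, so these functions are lower semicontinuous. Put
$C=10/\epsilon^2$.

\begin{lemma}\label{minimax}
One of the following holds.
\begin{enumerate}[(a)]
\item Some finite convex combination $\sum w_jf_j+\sum w_j'f_j'$ is greater than
$C$ everywhere on $\Omega$.
\item Some Borel probability measure $\mu$ on $\Omega$ satisfies
$\int f_j\,d\mu\le C$ and $\int f_j'\,d\mu\le C$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (a) fails. Let $h_1,\dots,h_n$ be continuous functions, each dominated
by some $f_j$ or $f_j'$. Every convex combination of the $h_i$ is somewhere at
most $C$. By the separation theorem in $\R^n$, the compact convex set of vectors
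$(\int h_i\,d\mu)_i$ meets $(-\infty,C]^n$. By weak-$*$ compactness, one measure
$\mu$ satisfies $\int h\,d\mu\le C$ for all such functions $h$. Each $f_j$ and
$f_j'$ is an increasing limit of continuous functions, so (b) holds.
\end{proof}

\begin{lemma}\label{casea}
In case \textup{(a)}, some representation has a self-map of finite type with
defect at most $\epsilon$ and wandering almost fixed set.
\end{lemma}

\begin{proof}
Choose $n$ so that the terms with non-zero weight have index at most $n$, and
the corresponding maps depend only on the first $n$ levels. For $u\in\U^n$, let
$\omega(u)$ be the point that is finite at every level and has
\[
 z_j=\frac{u_j}{\epsilon\sqrt{w_j}}\ \text{ if }w_j>0,\qquad
 z_j=u_j\ \text{ if }w_j=0,\ j\le n,\qquad z_j=0\ \text{ if }j>n.
\]
The map $u\mapsto\omega(u)$ is equivariant. On $H=\U^n\oplus\ell^2(G)^n$ define
$\Xi(u,u')=(\Xi_1(u),\Xi_2(u))$, where
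\[
 \Xi_1(u)=\Big(\epsilon\sqrt{w_j}\,\xi_j(\omega(u))\Big)_{j\le n},\qquad
 \Xi_2(u)=\Big(\epsilon\sqrt{w_j'}\,\xi_j'(\omega(u))\Big)_{j\le n}.
\]
This map has finite type. Its defect is at most $\epsilon$ because the weights
sum to one. Condition (a) gives
\[
 \|u-\Xi_1(u)\|^2+\|\Xi_2(u)\|^2>\epsilon^2C=10\quad\text{for all }u.
\]
Thus for $(u,u')\in K$ we have $\|\Xi_2(u)\|>3$ and $\|u'-\Xi_2(u)\|\le1$. If
also $g(u,u')\in K$, then $\|g\Xi_2(u)-\Xi_2(gu)\|\le2$, whence
$(g\Xi_2(u),\Xi_2(gu))\ge7$. The range of $\Xi_2$ is a precompact subset of
$\ell^2(G)^n$, so this can happen for only finitely many $g$.
\end{proof}

We turn to case (b). The first step is to make the measure ergodic.

\begin{lemma}\label{erg}
In case \textup{(b)}, there is a Borel probability measure $\nu$ on $\Omega$,
giving every invariant Borel set measure zero or one, with the following
properties. Here $C'=2C+1$.
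\begin{enumerate}[(i)]
\item For every bounded Borel $\xi:\Omega\to\U$ of defect at most one, there is
an equivariant Borel map $\eta$ with $\int\|\xi-\eta\|^2d\nu\le C'$.
\item Every bounded Borel $\xi:\Omega\to\ell^2(G)$ of defect at most one
satisfies $\int\|\xi\|^2d\nu\le C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix positive numbers $c_g$ with sum one. The measure $\sum c_g\,g_*\mu$ is
quasi-invariant, so it has an ergodic decomposition over an invariant Borel map
$y$ on $\Omega$ \cite{GS}. Disintegrate $\mu=\int\mu_y\,dy$ over the same map.
Almost every $\mu_y$ is absolutely continuous with respect to an ergodic
measure, so it gives invariant sets measure zero or one. Put
\[
 a_j(y)=\inf_l\int\|\xi_j-z_l\|^2d\mu_y,\qquad
 b_j(y)=\int\|\xi_j'\|^2d\mu_y.
\]

Fix $n$. Partition $\Omega$ into invariant Borel sets $E_1,\dots,E_n$ such that
$a_j(y)=\max_{i\le n}a_i(y)$ on $E_j$. By invariance, the map
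$\xi=\sum_j1_{E_j}\xi_j$ has defect at most one. By Lemma \ref{approx} it is an
$L^2(\mu)$-limit of terms $\xi_l$, and $\int\|\xi_l-z_l\|^2d\mu\le C$ by (b).
Hence
\[
 \int\max_{j\le n}a_j(y)\,dy\le\inf_l\int\|\xi-z_l\|^2d\mu\le C.
\]
Letting $n\to\infty$ gives $\int\sup_ja_j\,dy\le C$. In the same way
$\int\sup_jb_j\,dy\le C$. So $\sup_ja_j(y)+\sup_jb_j(y)\le2C$ on a set of
positive measure. Take $\nu=\mu_y$ for a typical $y$ in this set, and apply
Lemma \ref{approx} to $\nu$.
\end{proof}

\begin{lemma}\label{caseb}
With $\nu$ as above and $\bar\nu=\sum c_g\,g_*\nu$, the action of $G$ on
$(\Omega,\bar\nu)$ is Kazhdan and not proper.
\end{lemma}

\begin{proof}
The action is nonsingular and ergodic. An equivariant map to $\ell^2(G)$ has
constant norm. After a change on an invariant null set it is bounded, Borel and
of defect zero. Lemma \ref{erg}(ii) applies to all its multiples, so it
vanishes. Thus the action is not proper.

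Next let $H$ be any representation, and let $\xi:\Omega\to H$ be a bounded Borel
map of defect at most $1/2$. We claim that there is an equivariant
$\eta:\Omega\to H$ with
\begin{equation}\label{poin}
 \int\|\xi-\eta\|^2d\nu\le C'.
\end{equation}
With $W_k$ as in line \eqref{voic}, the map $W_k\xi$ has defect at most one for
large $k$. Let $\eta_k$ be the equivariant map given by Lemma \ref{erg}(i). It
has constant norm, at most $\|\xi\|_\infty+\sqrt{C'}$. Let $\eta$ be a weak-$*$
limit point of $W_k^*\eta_k$ in $L^\infty(\Omega,\bar\nu;H)$. It is equivariant
because $\|W_k^*g-gW_k^*\|\to0$, and line \eqref{poin} follows from weak lower
semicontinuity of the norm.

Now let $\xi_n:\Omega\to H$ be almost equivariant, with $\|\xi_n\|\le1$. Fix
$R\in\N$. Let $d_n(\omega)$ be the least number of steps by elements of $S$
needed to move $\omega$ into the set $\{\partial\xi_n>1/R\}$, and put
$\chi_n=\min(1,d_n/R)$. Then $\chi_n\to1$ in measure, and $\chi_n\xi_n$ has
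defect at most $2/R$. Applying line \eqref{poin} to $R\chi_n\xi_n/4$ gives
equivariant maps $\eta_{n,R}$ with
\[
 \int\|\chi_n\xi_n-\eta_{n,R}\|^2d\nu\le16C'/R^2.
\]
Letting $R$ grow slowly with $n$, we obtain equivariant maps $\eta_n$ with
$\xi_n-\eta_n\to0$ in $\nu$-measure. By almost equivariance the same holds for
each $g_*\nu$, and so for $\bar\nu$.
\end{proof}

Lemmas \ref{minimax}, \ref{casea} and \ref{caseb} together prove the following.

\begin{theorem}\label{dichthm}
If every Kazhdan action of $G$ is proper, then $G$ is nonlinearly
a-T-menable.\qed
\end{theorem}

\section{The Bott-Dirac operator of a nonlinear map}\label{bott}

In this section representations $H$ are regarded as real Hilbert spaces. We
first record what we need from the construction of Higson and Kasparov. As our
normalization differs from theirs, we include the proof.

\begin{lemma}\label{osc}
For every representation $H$ there is a graded representation $\F$ carrying:
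\begin{itemize}
\item odd self-adjoint operators $c(v)$ with $c(v)^2=\|v\|^2$;
\item for each $n\ge1$, even self-adjoint operators $X_n(v)$ that commute with
each other and with all the $c(w)$;
\item for each $n\ge1$, an odd self-adjoint operator $Q_n$.
\end{itemize}
The operators $c(v)$ and $X_n(v)$ depend linearly and equivariantly on $v\in H$,
and the following hold.
\begin{enumerate}[(i)]
\item $Q_n$ has compact resolvent. Its kernel is spanned by an even invariant
vector, the \emph{vacuum}, and its other eigenvalues have modulus at least
$1/n$.
\item Each $g\in G$ preserves the domain of $Q_n$, and
$\|(gQ_ng^{-1}-Q_n)\psi\|\le\kappa_gn^{-1}\|Q_n\psi\|$ for a constant
$\kappa_g$.
\item For $\xi,v\in H$ with $\|v\|\le1$, there are $\delta_n\to0$ such that
\[
 \|(X_n(v)-(\xi,v))\psi\|\le\|(Q_n-c(\xi))\psi\|+\delta_n\|\psi\|.
\]
\item $\|[\chi(X_n(v)),(Q_n+i)^{-1}]\|\to0$ for all $v\in H$ and
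$\chi\in C[-\infty,\infty]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a quasi-central approximate unit $(p_j)$ of finite rank positive
contractions on $H$, with $p_{j+1}p_j=p_j$ and $\sum_j\|[p_j,g]\|<\infty$ for
each $g$. The operator $k=\sum_j(1-p_j)$ is positive and has compact resolvent.
Each $g$ preserves its domain, and $\kappa_g=\|gkg^{-1}-k\|$ is finite. Let
$(e_i)$ be an orthonormal basis of eigenvectors of $k$.

Let $\F$ be the tensor product of the symmetric and the antisymmetric Fock
spaces of $H\otimes_\R\C$, graded by parity in the second factor. Write $a(v)$
and $b(v)$ for the respective annihilation operators, and $N$ for the total
number operator. For a symmetric operator $T$ on $H$ put
\[
 Q(T)=\sum_i\big(a(Te_i)^*b(e_i)+a(Te_i)b(e_i)^*\big).
\]
This is linear and equivariant in $T$. The commutation relations show that
$Q(T)^2$ is the sum of the second quantizations of $T^2$ on the two factors. In
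particular $\|Q(T)\psi\|\le\|T\|\,\|N^{1/2}\psi\|$ for bounded $T$. With
$\hbar=1/n$ and $T_n=\hbar+\hbar^2k$, define
\[
 Q_n=Q(T_n),\qquad X_n(v)=\tfrac\hbar2\big(a(v)+a(v)^*\big),\qquad
 c(v)=b(v)+b(v)^*.
\]
Then $Q_n^2\ge\hbar^2N$, and (i) follows by diagonalizing $Q_n^2$ in the
occupation number basis. The finite particle vectors built from the domain of
$k$ form an invariant core. On it
$gQ_ng^{-1}-Q_n=\hbar^2Q(gkg^{-1}-k)$, which gives (ii).

For $\|v\|\le1$ we have
\begin{equation}\label{gard}
 \|X_n(v)\psi\|\le\hbar\|(N+1)^{1/2}\psi\|\le\|Q_n\psi\|+\hbar\|\psi\|.
\end{equation}
If $\xi$ is a finite combination of the $e_i$, the Weyl unitary that takes
$a(v)$ to $a(v)-(\xi,v)/\hbar$ takes $X_n(v)$ to $X_n(v)-(\xi,v)$, and $Q_n$ to
$Q_n-c(\xi+\hbar k\xi)$. This gives (iii) for such $\xi$, and the general case
follows by approximating $\xi$ in norm.

It suffices to prove (iv) for $\chi=\arctan$. If $v$ is a finite combination of
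the $e_i$, then $[Q_n,X_n(v)]$ has norm $\hbar\|T_nv\|/2$, which tends to zero.
Since $\chi'$ has integrable Fourier transform, $[Q_n,\chi(X_n(v))]$ tends to
zero as well. For general $v$, use density and the estimate
\[
 \|(\chi(X_n(v))-\chi(X_n(v')))(Q_n\pm i)^{-1}\|\le2\|v-v'\|,
\]
which follows from line \eqref{gard}.
\end{proof}

For the rest of the section, fix $\Xi:H\to H$ as in Definition \ref{nl}, with
defect at most $\epsilon$ on $S$ and wandering almost fixed set $K$. Let $\V$ be
a countable dense $G$-invariant rational subspace of $H$ containing the vectors
$v_i$ that define $\Xi$. We now write $\Omega$ for the closure of $H$ in
$[-\infty,\infty]^\V$. The map $\Xi$ extends continuously to $\Omega$ with the
same defect, and $K$ is a compact subset of $\Omega$.

The joint functional calculus of the $X_n(v)$ is an equivariant
$*$-homomorphism $\phi\mapsto\phi(X_n)$ from $C(\Omega)$ to $\B(\F)$. Writing
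$\Xi=\sum\phi_iw_i$ with $\phi_i\in C(\Omega,\R)$ and $w_i\in H$, we define
\[
 \zeta_n=\sum_i\phi_i(X_n)c(w_i),\qquad D_n=Q_n-\zeta_n.
\]
We have $\|\zeta_n\|\le\|\Xi\|_\infty$, and
$\|g\zeta_ng^{-1}-\zeta_n\|\le\epsilon$ for $g\in S$. Join $nQ_n$ to $Q_n$ by
scaling, and then $Q_n$ to $D_n$ linearly. We call the result the \emph{standard
path}. It consists of odd self-adjoint operators with compact resolvent, and it
is norm resolvent continuous. By Lemma \ref{osc}(ii), if $n$ is large then every
$D$ on the standard path satisfies
\begin{equation}\label{inv}
 \|(gDg^{-1}-D)\psi\|\le2\epsilon(\|D\psi\|+\|\psi\|)\quad\text{for }g\in S.
\end{equation}

We now pass to the limit $n\to\infty$. Inside
$\prod_n\B(\F)/\bigoplus_n\B(\F)$, let $\mathcal D$ be the $C^*$-algebra
generated by the image of $C(\Omega)$, the $c(v)$, the grading operator $J$, and
the sequence $r=((Q_n+i)^{-1})_n$. By Lemma \ref{osc}, $r$ is $G$-invariant and
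$C(\Omega)$ is central in $\mathcal D$. Let $\A$ be the ideal of $\mathcal D$
generated by $r$. It is a separable $G$-$C^*$-algebra whose elements are
represented by sequences of compact operators.

Let $\zeta\in\mathcal D$ be self-adjoint, and let $t>\|\zeta\|$. Dropping the
index $n$ for elements of the quotient, we have
\begin{equation}\label{neu}
 (Q-\zeta+it)^{-1}=(Q+it)^{-1}\sum_{m\ge0}\big(\zeta(Q+it)^{-1}\big)^m.
\end{equation}
Hence $f(Q-\zeta)\in\A$ for all $f\in C_0(\R)$. Moreover, the image of this
element in a representation of $\mathcal D$ depends on $\zeta$ only through the
image of $\zeta$.

\begin{lemma}\label{supp}
If $f\in C_0(\R)$ vanishes outside $[-1,1]$ and $\phi\in C(\Omega)$ vanishes on
$K$, then $\|\phi(X_n)f(D_n)\|\to0$.
\end{lemma}

\begin{proof}
Let $\pi$ be an irreducible representation of $\mathcal D$. The central
subalgebra $C(\Omega)$ acts by evaluation at some $\omega$. It suffices to show
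that $\pi$ kills the sequence $(f(D_n))$ when $\omega\notin K$. Put
$\xi=\Xi(\omega)$. By line \eqref{neu}, this sequence has the same image as
$f(Q-c(\xi))$.

There is a $v\in\V$ with $\|v\|\le1$ and $|\omega(v)-(\xi,v)|>1$. Otherwise
$\omega$ would be a bounded linear functional, so a point of $H$, within
distance one of $\Xi(\omega)$. Choose $1<\alpha<\beta<|\omega(v)-(\xi,v)|$. Let
$f_1$ and $\chi$ be continuous functions with values in $[0,1]$ such that $f_1$
is one on $[-1,1]$ and zero outside $[-\alpha,\alpha]$, while $\chi$ is zero on
$[-\beta,\beta]$ and one at $\omega(v)-(\xi,v)$. By Lemma \ref{osc}(iii),
\[
 \|\chi(X(v)-(\xi,v))\,f_1(Q-c(\xi))\|\le\alpha/\beta
\]
in $\mathcal D$. The first factor is sent to one by $\pi$, so
$\|\pi(f_1(Q-c(\xi)))\|<1$. As $f=ff_1^m$ for every $m$, we are done.
\end{proof}

\begin{lemma}\label{proper}
Let $f$ be as in Lemma \ref{supp}.
\begin{enumerate}[(i)]
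\item There is a $G$-invariant ideal $\PP$ of $\mathcal D$, contained in $\A$
and independent of $f$, that is a proper $G$-$C^*$-algebra and contains
$(f(D_n))$.
\item There are even contractions $V_n:\F\to\F\otimes\ell^2(G)$ with
\[
 \|f(D_n)\big(V_n^*(g\otimes\lambda_g)V_n-g\big)\|\to0\quad\text{for }g\in S.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Give $Y=GK$ the direct limit topology of its compact subsets $FK$, where
$F\subseteq G$ is finite. As $K$ is wandering, each $FK$ meets only finitely
many translates of $K$. The complement of the other translates is an open
neighbourhood of $FK$ with compact closure. Thus $Y$ is a locally compact,
second countable, proper and cocompact $G$-space.

Let $\A_F$ consist of the elements of $\A$ annihilated by every function in
$C(\Omega)$ that vanishes on $FK$. Let $\PP$ be the closure of the union of the
ideals $\A_F$. The algebra $C(FK)$ acts unitally and centrally on $\A_F$. These
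actions combine to a non-degenerate, central, equivariant action of $C_0(Y)$ on
$\PP$. With Lemma \ref{supp}, this proves (i).

A cut-off function on $Y$ gives a continuous equivariant map from $Y$ to the
non-negative unit vectors of $\ell^2(G)$, whose values on $SK$ are supported in
one finite set. Extend its restriction to $SK$ to a continuous map $\theta$ from
$\Omega$ to the unit ball of a finite dimensional coordinate subspace. Write
$\theta_h$ for the coordinates of $\theta$, and put
$V_n\psi=\sum_h\theta_h(X_n)\psi\otimes\delta_h$. Then
\[
 V_n^*(g\otimes\lambda_g)V_n=\phi_g(X_n)\,g,\qquad
 \phi_g(\omega)=(\theta(\omega),\lambda_g\theta(g^{-1}\omega)).
\]
For $g\in S$ the function $\phi_g$ is one on $K$, so (ii) follows from Lemma
\ref{supp}.
\end{proof}

\section{Proving the conjecture}\label{proof}

In this section $G$ is nonlinearly a-T-menable, and tensor products of
$C^*$-algebras and unadorned crossed products are maximal.

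Fix an odd continuous function $\chi:\R\to[-1,1]$ equal to one on
$[1/2,\infty)$, and put $u=-\exp(i\pi\chi)$. For an odd self-adjoint operator
$D$ with compact resolvent on a graded Hilbert space, define
\[
 e(D)=\tfrac12(1-Ju(D)),\qquad e_0=\tfrac12(1-J).
\]
Since $Ju(D)J=u(D)^*$, these are projections. Their difference is
$-\frac12J(u-1)(D)$, which is compact because $u-1$ is supported in
$[-1/2,1/2]$. At the start of the standard path we have
$e(nQ_n)=e_0+e_{vac}$, where $e_{vac}$ is the projection onto the vacuum.

The function $u-1$ is a uniform limit of polynomials in $(x\pm i)^{-1}$. By the
resolvent identity there is thus a function $\delta(\epsilon)$, tending to zero
with $\epsilon$, such that line \eqref{inv} implies
\begin{equation}\label{einv}
 \|ge(D)g^{-1}-e(D)\|\le\delta(\epsilon)\quad\text{for }g\in S.
\end{equation}

\begin{theorem}\label{maxbc}
The maximal assembly map for $G$ is an isomorphism for every separable
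$G$-$C^*$-algebra $A$.
\end{theorem}

\begin{proof}
We first prove surjectivity. Replacing $A$ by its suspension, its unitization
and matrix algebras, it suffices to treat the class of a projection
$p\in A\rtimes G$ with $A$ unital. Choose $q=\sum_{s\in S}a_su_s$ with
$\|p-q\|<1/8$, and then $\epsilon$ with $\delta(\epsilon)\sum\|a_s\|<1/4$.

Let $B$ be a $G$-$C^*$-algebra with an invariant self-adjoint unitary multiplier
$J$. Let $B^\sharp$ be the split extension of $\C^2$ by $B$ obtained by formally
adjoining $1$ and $J$. Suppose $e\in e_0+B$ is a projection with
$\|s(e)-e\|\le\delta(\epsilon)$ for $s\in S$. In
$(A\otimes B^\sharp)\rtimes G$ we have $\|[p,e]\|<1/2$, so $1/2$ is not in the
spectrum of $epe$. Define
\[
 \langle p,e\rangle=[1_{(1/2,\infty)}(epe)]-[pe_0]
 \in K_0((A\otimes B)\rtimes G).
\]
This class is natural in $B$, and is constant along norm continuous paths of
such projections.

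Apply Section \ref{bott} to $S$ and $\epsilon$. For large $n$, the standard path
and line \eqref{einv} give
\begin{equation}\label{same}
 \langle p,e(D_n)\rangle=[p\otimes e_{vac}]
 \in K_0((A\otimes\K(\F))\rtimes G).
\end{equation}
Let $\PP_m$ be the preimage of $\PP$ in $\prod_{n\ge m}\K(\F)$, so that $\PP$ is
the direct limit of the $\PP_m$. By Lemma \ref{proper}(i), for large $m$ the
sequence $(e(D_n))_{n\ge m}$ lies in $e_0+\PP_m$. It defines a class
$x_m\in K_0((A\otimes\PP_m)\rtimes G)$, and these classes are compatible.

The algebra $A\otimes\PP$ is proper, so its assembly map is an isomorphism
\cite{CEM}. Both sides of the maximal assembly map commute with direct limits of
coefficient algebras; for the left side see \cite[Section 7]{CE}. Hence $x_m$ is
in the image of assembly for large $m$. Evaluating at $n=m$ shows that the class
in line \eqref{same} is in the image of assembly. The map
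$a\mapsto a\otimes e_{vac}$ is a $KK^G$-equivalence, so $[p]$ is in the image
too.

For injectivity we use \cite{MN}. There is an exact triangle
$A'\to A\to A''\to\Sigma^{-1}A'$ in $KK^G$ such that assembly is an isomorphism
for $A'$, and $K_*^{top}(G;A'')=0$. Surjectivity for $A''$ gives
$K_*(A''\rtimes G)=0$. So $A'\to A$ induces isomorphisms on both sides of the
assembly map, and the result follows.
\end{proof}

To obtain $K$-amenability we must let $S$ and $\epsilon$ vary continuously. We
use the theorem of Houghton-Larsen and Thomsen \cite{HT}: for separable $B$, the
group $KK(B,\C)$ is naturally the group of homotopy classes of completely
positive contractive asymptotic morphisms from $\Sigma B$ to $\Sigma\K$. Here
$\Sigma=C_0(\T\setminus\{1\})$.

\begin{theorem}\label{kamen}
The group $G$ is $K$-amenable.
\end{theorem}

\begin{proof}
Let $S_1\subseteq S_2\subseteq\cdots$ exhaust $G$. Fix an even function
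$f:\R\to[0,1]$ that is continuous, one on $[-1/2,1/2]$ and zero outside
$[-1,1]$. For each $k$, apply Section \ref{bott} to $S_k$ and $\epsilon=1/k$,
with $n$ large. This gives a graded representation $\F_k$, a standard path
$D^k(s)$ for $s\in[0,1]$ satisfying line \eqref{inv}, and a contraction $V^k$
with
\begin{equation}\label{temp}
 \|f(D^k(1))\big((V^k)^*(g\otimes\lambda_g)V^k-g\big)\|\le1/k
 \quad\text{for }g\in S_k.
\end{equation}
The spectral subspace of $D^k(0)$ for $(-1,1)$ is the vacuum line.

Let $\F$ be the graded tensor product of all the $\F_k$ with respect to their
vacuum vectors, and let $\pi$ be the representation of $C^*_{\max}(G)$ on it.
Let $\mathbf s=(s_k)$ be a finitely supported sequence in $[0,1]$. Form the
graded sum $D(\mathbf s)=\sum_kD^k(s_k)$ on a finite tensor product of the
$\F_k$ that includes the support. Let $e(\mathbf s)$ be $e(D(\mathbf s))$ on
this subspace of $\F$, and $e_0$ on its complement. The summands anticommute, so
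\begin{equation}\label{sq}
 D(\mathbf s)^2=\sum_kD^k(s_k)^2.
\end{equation}
Hence a factor with $s_k=0$ contributes only its vacuum to the spectral subspace
for $(-1,1)$, and $e(\mathbf s)$ does not depend on which such factors are
included.

Define a path $\mathbf s(t)$ for $t\ge1$ as follows. At $t=k$ the only non-zero
coordinate is $s_k=1$. During $[k,k+1]$ we raise $s_{k+1}$ to one, pause, and
then lower $s_k$ to zero. Put $e_{t,\theta}=e(\theta\mathbf s(t))$ for
$\theta\in[0,1]$. This is a norm continuous family. For $t\in[k,k+1]$ only two
factors are involved, so by line \eqref{sq} their sum satisfies line \eqref{inv}
for $S_k$ and $\epsilon=2/k$. Therefore $e_{t,\theta}$ asymptotically commutes
with $\pi$, uniformly in $\theta$. The same is true of the unitaries
\[
 v_{t,\theta}(z)=(ze_{t,\theta}+1-e_{t,\theta})(ze_0+1-e_0)^*,\qquad z\in\T,
\]
which lie in $1+\Sigma\K(\F)$. Thus $h\otimes a\mapsto h(v_{t,\theta})\pi(a)$ is
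a homotopy of asymptotic morphisms from $\Sigma C^*_{\max}(G)$ to
$\Sigma\K(\F)$.

We make it completely positive and contractive by replacing it with
\begin{equation}\label{cp}
 h\otimes a\mapsto\sum_ih(z_i)\,\rho_i(v_{t,\theta})\,\pi(a)\,
 \rho_i(v_{t,\theta}).
\end{equation}
Here the $\rho_i\in\Sigma$ are finitely many non-negative functions with small
supports, containing the points $z_i$, such that $\sum\rho_i^2\le1$ with equality
outside a small neighbourhood of $1$. We refine these data sufficiently slowly
as $t\to\infty$, interpolating linearly between successive choices. At
$\theta=0$ we have $e_{t,0}=e_0+e_{vac}$, so line \eqref{cp} represents the
trivial representation.

Now take $\theta=1$, and suppose $s_k(t)=1$. By line \eqref{sq}, the operator
$f(D^k(1))\otimes1$ acts as the identity on $e_{t,1}-e_0$ from both sides, and
it commutes with $e_0$. So it acts as the identity on $v_{t,1}-1$, and on each
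$\rho_i(v_{t,1})$. Let $\Theta_k(g)$ be the tensor product of
$(V^k)^*(g\otimes\lambda_g)V^k$ with the action of $g$ on the other factors. By
Fell absorption, $\Theta_k$ extends to a completely positive contraction on
$C^*_\red(G)$. By line \eqref{temp}, replacing $\pi$ with $\Theta_k$ in line
\eqref{cp} changes the value at $h\otimes g$ by at most $\|h\|/k$ when
$g\in S_k$. We make this replacement for all $t$, passing linearly from
$\Theta_k$ to $\Theta_{k+1}$ during the pause. The result is an equivalent
completely positive asymptotic morphism that factors through
$\Sigma C^*_\red(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(i) are
Proposition \ref{necessary} and Theorems \ref{dichthm} and \ref{kamen}. Theorem
\ref{maxbc} treats the maximal assembly map. For a $K$-amenable group and a
correspondence functor $\rtimes_\tau$, such as the reduced one, the quotient map
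$A\rtimes_{\max}G\to A\rtimes_\tau G$ is a $KK$-equivalence
\cite[Section 6]{BEW}. On separable algebras $\rtimes_\E$ agrees with a
correspondence functor \cite[Section 8]{BEW}.
\end{proof}

\section{An application to property FW}\label{fw}

A subset $M$ of a $\Gamma$-set $X$ is \emph{commensurated} if $gM\triangle M$ is
finite for all $g\in\Gamma$. The group $\Gamma$ has \emph{property FW} if the
sizes of these finite sets are always bounded. Equivalently, every action of
$\Gamma$ on a CAT(0) cube complex has bounded orbits. A countable group with
property FW is finitely generated. See \cite{Co} for these facts.

Throughout this section $(Z,\mu)$ is a Kazhdan action of $G$. A \emph{discrete
factor} is an equivariant measurable map from $Z$ to a countable $G$-set. Let
$\B$ be the $\sigma$-algebra generated by all discrete factors, modulo null
sets. We use the total variation norm on measures.

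\begin{lemma}\label{family}
For every $\delta>0$ there are probability measures $m$ and $m_z$ $(z\in Z)$ on
$\B$, absolutely continuous with respect to $\mu$, such that $z\mapsto m_z$ is
equivariant and $\B$-measurable, and the set
$Y=\{z~|~\|m_z-m\|\le2\delta\}$ has $m(Y)\ge1-\delta$.
\end{lemma}

\begin{proof}
Products of discrete factors are discrete factors. So by separability, $\B$ is
generated by an increasing sequence of $\sigma$-algebras $\B_n$ of discrete
factors. Let $A_n(z)$ be the atom of $\B_n$ containing $z$. Let $\xi_n(z)$ be
its normalized indicator function, a unit vector in the Koopman representation
$L^2(Z,\B,\mu)$. If $r_g$ is the density of $A\mapsto\mu(gA)$ on $\B$, then
\[
 \langle g\xi_n(z),\xi_n(gz)\rangle=
 \frac{\mathbb E[r_g^{1/2}|\B_n](z)}{\mathbb E[r_g|\B_n](z)^{1/2}}.
\]
This tends to one almost everywhere, by martingale convergence. So $(\xi_n)$ is
almost equivariant. For large $n$ there is thus an equivariant map $\eta$ of
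norm one with $\|\eta(z)-\xi_n(z)\|\le\delta$ outside a set of measure less than
$\delta$. Some atom $A$ of $\B_n$ meets this set in a proportion less than
$\delta$. Let $m$ be $\mu$ conditioned on $A$, and let $m_z=|\eta(z)|^2\mu$.

For each $k$ and each $t>0$, the finite set of atoms of $\B_k$ with $m_z$-mass
greater than $t$ depends equivariantly on $z$. It is therefore a discrete
factor, and it follows that $z\mapsto m_z$ is $\B$-measurable.
\end{proof}

Suppose $M\subseteq X$ is commensurated by a subgroup $\Gamma$ of $G$. We may
assume $X$ is countable. Then $\Gamma$ acts isometrically on the affine Hilbert
space $E=1_M+\ell^2(X,\R)$. It preserves the countable subset $\mathcal C$ of
indicator functions.

\begin{lemma}\label{walls}
Let $Z'\subseteq Z$ be a $\Gamma$-invariant set whose translates, indexed by
$G/\Gamma$, partition $Z$. Then there is a $\Gamma$-equivariant $\B$-measurable
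map $Z'\to\mathcal C$.
\end{lemma}

\begin{proof}
Let $H_n$ be the representation of $\Gamma$ spanned by unit vectors $v_x$, for
$x\in\mathcal C$, with $\langle v_x,v_y\rangle=\exp(-\|x-y\|^2/n)$. Induce it to
$G$, and choose coset representatives $r$, including the identity. The maps
defined by $\xi_n(z)=rv_{1_M}$ for $z\in rZ'$ form an almost equivariant
sequence, with values in the direct sum of the induced representations. Take a
nearby equivariant map for large $n$, restrict it to $Z'$, and project to $H_n$.
This gives a non-zero $\Gamma$-equivariant map $\eta:Z'\to H_n$. It is almost
everywhere non-zero because $\Gamma$ is ergodic on $Z'$.

The function $x\mapsto|\langle\eta(z),v_x\rangle|$ on $\mathcal C$ is non-zero
and tends to zero as $\|x-1_M\|\to\infty$. The set where it exceeds half its
supremum is thus non-empty and bounded. Its circumcentre is a function on $X$
belonging to $E$, and we take the indicator of the set where this function
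exceeds $1/2$. The resulting map $Z'\to\mathcal C$ is measurable and
equivariant. It induces a discrete factor $Z\to G\times_\Gamma\mathcal C$, so it
is $\B$-measurable.
\end{proof}

\begin{theorem}\label{fwthm}
A countable group with a non-proper Kazhdan action has an infinite finitely
generated subgroup with property FW.
\end{theorem}

\begin{proof}
Apply Lemma \ref{family} with $\delta=1/200$. Let $\Gamma$ be the subgroup
generated by $T=\{g~|~\mu(gY\cap Y)>0\}$, and put $Z'=\Gamma Y\in\B$. Modulo
null sets, the translates of $Z'$ indexed by $G/\Gamma$ are disjoint, and they
cover $Z$ by ergodicity. Hence $Z$ maps equivariantly to $G/\Gamma$. As the
action is not proper, $\Gamma$ is infinite. To show that $\Gamma$ has property
FW, it suffices to find a fixed point in any affine space $E$ as above.

Let $\rho>0$, and let $\sigma$ be a non-zero finite positive measure on $E$. Let
$c_\rho(\sigma)$ be the unique minimizer of the coercive, strictly convex
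function
\[
 \Phi_\sigma(x)=\int\Big(\sqrt{\rho^2+\|x-y\|^2}
 -\sqrt{\rho^2+\|1_M-y\|^2}\Big)\,d\sigma(y).
\]
It depends equivariantly and continuously on $\sigma$. Suppose $\sigma$ is a
probability measure carried by a closed ball of radius $\rho$. Then
$c=c_\rho(\sigma)$ lies in that ball. Within distance $\rho/2$ of $c$, the
Hessian of $\Phi_\sigma$ is at least
$\rho^2(\rho^2+(5\rho/2)^2)^{-3/2}>1/(20\rho)$. So the outward derivative of
$\Phi_\sigma$ on the sphere of radius $\rho/2$ about $c$ is at least $1/40$. The
integrand is $1$-Lipschitz in $x$, and therefore
\begin{equation}\label{centre}
 \|\sigma'-\sigma\|<1/40\quad\Longrightarrow\quad
 \|c_\rho(\sigma')-c_\rho(\sigma)\|\le\rho/2.
\end{equation}

Call a ball $B(x,\rho)$ \emph{good} if there is a $\Gamma$-equivariant
$\B$-measurable map $b:Z'\to E$ with $m(b^{-1}B(x,\rho))\ge1-\delta$. Since
$m(Z')\ge1-\delta$, Lemma \ref{walls} gives a ball for which this holds with
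$1-\delta$ replaced by $1-5\delta/4$; we call this ball good as well. Given a
good ball and its map $b$, let $\tilde m$ be $m$ conditioned on
$b^{-1}B(x,\rho)$. Define
\[
 x'=c_\rho(b_*\tilde m),\qquad b'(z)=c_\rho\big(b_*(m_z|_{Z'})\big).
\]
The measure $m_z|_{Z'}$ is non-zero for $z\in Y$, and so by equivariance for
$z\in Z'$. Thus $b'$ is a $\Gamma$-equivariant $\B$-measurable map on $Z'$. For
$z\in Y$ we have
\[
 \|m_z|_{Z'}-\tilde m\|\le2\delta+5\delta/2<1/40.
\]
By line \eqref{centre}, $b'$ maps $Y$ into $B(x',\rho/2)$. So this ball is good,
and $\|x'-x\|\le\rho$.

Iterating, we obtain convergent centres $x_k$ and equivariant maps sending $Y$
into $B(x_k,2^{-k}\rho)$. Each $g\in T$ moves a positive measure subset of $Y$
into $Y$, so $\|gx_k-x_k\|\le2^{1-k}\rho$. The limit of the $x_k$ is fixed by
$T$, and hence by $\Gamma$.
\end{proof}

\begin{corollary}\label{fwcor}
Suppose every infinite finitely generated subgroup of $G$ admits an unbounded
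action on a CAT(0) cube complex. Then $G$ is $K$-amenable, and it satisfies the
Baum-Connes conjecture with coefficients for the reduced, maximal and
$\E$-crossed products.\qed
\end{corollary}

Nothing is assumed here about the dimensions of the complexes or about the
stabilizers. In particular, the process of passing repeatedly to stabilizers
need not terminate, so the corollary is not an induction on a hierarchy of the
kind permitted by \cite{Pi,OO}.

\section{Concluding remarks and questions}\label{end}

\subsection{The role of exactness}

Baum, Guentner and Willett ask whether failure of exactness is the real cause of
the counterexamples to the conjecture, or only a way to detect them
\cite[Section 8.1]{BGW}. Theorem \ref{main} shows that it cannot act alone.
Unless $G$ has a non-proper Kazhdan action, the functor
$A\mapsto K_*(A\rtimes_\red G)$ agrees with its maximal version, whether or not
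$G$ is exact.

\subsection{Groups with Kazhdan actions}

The converse in Theorem \ref{main} concerns $K$-amenability, and not the
conjecture itself. Hyperbolic groups with property (T) satisfy the reduced
conjecture with coefficients by Lafforgue's theorem \cite{La}. Our results say
nothing new about such groups, or about higher rank lattices.

\subsection{Further questions}

Definition \ref{kaz} tests only representations of $G$, whereas Zimmer's
property (T) tests all unitary cocycles over the action. The difference matters
for expanders of large girth, whose boundary actions can be a-T-menable
\cite[Section 7]{BGW}. This suggests the first two questions below.

\begin{question}
\begin{enumerate}[(i)]
\item Does the maximal conjecture with coefficients hold for every group that
has no non-proper action with property (T) in Zimmer's sense?
\item Is the maximal assembly map injective for every group that contains no
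weakly embedded expander with geometric property (T)?
\item Does Theorem \ref{main} extend to locally compact groups?
\end{enumerate}
\end{question}

\end{document}
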